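\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\renewcommand{\theconj}{\Alph{conj}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\comb}{\mathsf{comb}}
\renewcommand{\vec}[1]{\mathbf{#1}}

\title{On the integrality and positivity of mirror maps, via constant terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of the theorem of Bleau--Sheridan that the naive mirror map attached to Fano data has integer coefficients.
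The original proof rests on Delaygue's integrality criterion, and requires the monoid of non-negative relations to be free.
Ours needs neither, and applies to the true mirror map as well, so it establishes both of their integrality conjectures.
The idea is to write the logarithm of the mirror map as a constant term.
The same formula yields a bijective proof of their positivity theorem in rank one, and extends it to all hypersurfaces and all nef partitions.
An example of rank two shows that their positivity conjecture fails for general Fano data.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

A mirror map is the change of variables under which the periods of one family of Calabi--Yau varieties compute the curve counts of another.
For the quintic threefold it is built from the series
\[
\exp\left(\frac{\phi_1(z)}{\phi_0(z)}\right),\qquad
\phi_0=\sum_{k\ge0}\frac{(5k)!}{(k!)^5}z^k,\qquad
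\phi_1=\sum_{k\ge1}\frac{(5k)!}{(k!)^5}\left(\frac1{k+1}+\dots+\frac1{5k}\right)z^k.
\]
Both the harmonic sums and the exponential introduce denominators, and yet the result, $1+154z+155423z^2+\cdots$, has positive integer coefficients.
Bleau--Sheridan \cite{BS} proposed a generalization of this phenomenon which includes Calabi--Yau complete intersections in toric varieties, and proved it under additional hypotheses.
Their statements concern explicit power series, and no geometry will be needed below.

\subsection{The conjectures of Bleau--Sheridan}\label{sec:conj}

We follow the notation of \cite[Section 1.2]{BS}.
The data are vectors $\vec v_{ij}\in\Z^d$, indexed by $I=\{(i,j):1\le i\le p,\ 1\le j\le q_i\}$.
Put
\[
\V(\vec k)=\sum_{(i,j)\in I}k_{ij}\vec v_{ij},\qquad
K=\ker(\V\colon\Z^I\to\Z^d),\qquad K_0=K\cap\NN^I,
\]
\[
\Delta_i=\operatorname{conv}(\vec 0,\vec v_{i1},\dots,\vec v_{iq_i}),\qquad
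\Delta=\Delta_1+\dots+\Delta_p.
\]
It is a standing assumption that $\V$ is surjective and that the interior $\Delta^\circ$ contains $\vec 0$.
The data are \emph{Fano} if $\Delta^\circ\cap\Z^d=\{\vec 0\}$.

For $\vec k\in\Z^I$, write $\vec k_i=(k_{i1},\dots,k_{iq_i})$ for its $i$th block and $|\vec k_i|=\sum_jk_{ij}$.
Let $H(n)=\sum_{m=1}^n1/m$, and for $\vec k\in\NN^I$ let
\[
\comb(\vec k_i)=\frac{|\vec k_i|!}{\prod_jk_{ij}!},\qquad A(\vec k)=\prod_{i=1}^p\comb(\vec k_i).
\]
The \emph{naive mirror map} has components $z_{ij}\psi^{\mathrm n}_{ij}$, where $\psi^{\mathrm n}_{ij}=\exp(\phi_{ij}/\phi_0)$ and
\[
\phi_0=\sum_{\vec k\in K_0}A(\vec k)\,\vec z^{\vec k},\qquad
\phi_{ij}=\sum_{\vec k\in K_0}A(\vec k)\bigl(H(|\vec k_i|)-H(k_{ij})\bigr)\vec z^{\vec k}.
\]

\begin{conj}[\cite{BS}]\label{conj:A}
For Fano data and every $(i,j)\in I$:
\begin{enumerate}
\item the coefficients of $\psi^{\mathrm n}_{ij}$ are integers;
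\item the coefficients of $\log\psi^{\mathrm n}_{ij}$ are non-negative.
\end{enumerate}
\end{conj}

The map which occurs in mirror symmetry has an extra term.
Let $K_{ij}$ be the set of $\vec k\in K$ such that $k_{ij}<0$, all other entries are non-negative, and $|\vec k_i|\ge0$.
For such $\vec k$, define $A(\vec k)$ as before, replacing the factor $1/k_{ij}!$ by $(-1)^{k_{ij}+1}(-k_{ij}-1)!$.
The \emph{true mirror map} is given by
\[
\psi^{\mathrm t}_{ij}=\exp\left(\frac{\phi_{ij}+\tau_{ij}}{\phi_0}\right),\qquad
\tau_{ij}=\sum_{\vec k\in K_{ij}}A(\vec k)\,\vec z^{\vec k}.
\]
It is an ordinary power series after a monomial change of variables; see Section \ref{sec:true}.

\begin{conj}[\cite{BS}]\label{conj:B}
For Fano data and every $(i,j)\in I$, the coefficients of $\psi^{\mathrm t}_{ij}$ are integers.
\end{conj}

As explained in \cite{BS}, this contains the integrality conjecture of Batyrev--van Straten \cite{BvS}.

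\subsection{Known cases, and our results}

Integrality for the quintic goes back to Lian--Yau \cite{LY}.
Krattenthaler--Rivoal treated large families in one and in several variables \cite{KR1,KR2}, and Delaygue found a general criterion for factorial ratios, whose proof extends Dwork's theory of formal congruences \cite{Del}.
The main theorem of \cite{BS} is that Conjecture \ref{conj:A} (1) holds when $K_0\cong\NN^r$.
It is obtained by showing that the Fano condition is then equivalent to Delaygue's criterion, so that all of the arithmetic is supplied by \cite{Del}.
We prove it directly, with no hypothesis on $K_0$.

\begin{thm}\label{thm:naive}
Conjecture \ref{conj:A} (1) holds.
\end{thm}

The proof occupies Sections \ref{sec:ct} and \ref{sec:int}, and quotes no outside result.
A binomial identity expresses $\phi_{ij}/\phi_0$ through the expansion coefficients $h_{\vec u}$ of one rational function, and this removes the harmonic numbers from the problem.
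Integrality then comes down to a congruence for the $h_{\vec u}$, which follows from two short lemmas.
At no point do we estimate the valuation of a factorial or of a harmonic sum.

Bleau--Sheridan also prove that Conjecture \ref{conj:A} (2) holds when $K$ has rank $1$, even for non-Fano data, by checking log-convexity and monotonicity conditions from \cite{KR3}.
We recover this by observing that $h_{\vec u}$ counts walks.

\begin{thm}\label{thm:pos}
Suppose that $K$ has rank $1$, or that $p=1$, or that $\Delta$ is reflexive.
Then every $\phi_{ij}/\phi_0$ has non-negative coefficients. (The data need not be Fano in the first two cases.)
\end{thm}

The third case includes all nef partitions.
For general Fano data, however, Conjecture \ref{conj:A} (2) is false.

\begin{example}\label{eg:counter}
Take $p=3$, $d=4$, and
\begin{align*}
\vec v_{11}&=(1,0,0,1),&\vec v_{21}&=(0,1,0,1),&\vec v_{31}&=(0,0,1,-1),\\
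\vec v_{12}&=(-1,0,0,0),&\vec v_{22}&=(0,-1,0,0),&\vec v_{32}&=(0,0,-1,0).
\end{align*}
These vectors span $\Z^4$, and $K_0=\{(a,a;b,b;a+b,a+b):a,b\in\NN\}$ contains a vector with positive entries, so $\vec 0\in\Delta^\circ$.
Every $\vec u\in\Delta$ satisfies
\[
|u_1|,|u_2|,|u_3|\le1\qquad\text{and}\qquad-1\le2u_4-u_1-u_2+u_3\le2.
\]
The only lattice point at which all of these inequalities are strict is $\vec 0$, so the data are Fano.
Let $X$ and $Y$ be the monomials corresponding to $(a,b)=(1,0)$ and $(0,1)$.
Modulo $(X^2,Y^2)$ we have
\[
\phi_0\equiv1+4X+4Y+24XY,\qquad
\phi_{31}\equiv2X+2Y+14XY,\qquad
\phi_{31}/\phi_0\equiv2X+2Y-2XY.
\]
\end{example}

Less was known about Conjecture \ref{conj:B} when $\tau_{ij}\neq0$.
Beukers--Vlasenko proved integrality away from finitely many primes for certain symmetric one-parameter families \cite[Corollary 7.11]{BV3}.
Ganatra--Hanlon--Hicks--Pomerleano--Sheridan treated Greene--Plesser mirrors using homological mirror symmetry \cite{GHHPS}, and \cite[Section 1.3]{BS} reports analogous results for complete intersections in the thesis of Schug.
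For us it takes one more binomial identity.

\begin{thm}\label{thm:true}
Conjecture \ref{conj:B} holds.
\end{thm}

\begin{rmk}
The closest earlier work to our method is that of Beukers--Vlasenko, which builds on Katz \cite{Katz}.
For odd primes, the congruence we need (Proposition \ref{prop:gauss}) is essentially the one-interior-point case of \cite[Theorem 4.3 and Remark 4.6]{BV1}; see also \cite[Sections 1 and 3]{BV3}.
The use of the Cartier operator, the comparison of $D^\ell$ with its Frobenius twist, and the contraction argument in Section \ref{sec:gauss} are all taken from them.
We replace their completed modules by an elementary condition on supports, which shortens the argument and includes the prime $2$.
Our main contribution is the reduction of the integrality of mirror maps to this congruence.

A unique interior lattice point was used earlier to prove congruences for constant terms by Samol--van Straten \cite{SvS} and Mellit--Vlasenko \cite{MV}.
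Adolphson--Sperber \cite{AS} extract logarithmic solutions from generating series, and prove integrality for systems whose holomorphic solution is $1$; this corresponds to $D=1$ in Theorem \ref{thm:general} below.
Differentiating in an exponent is the method of Frobenius, and for $p=1$ the bijection in Section \ref{sec:pos} is the classical first-passage decomposition of a random walk \cite[Chapter XIII]{Feller}.
\end{rmk}

\begin{question}
In Example \ref{eg:counter}, the coefficient of $XY$ in $\psi^{\mathrm n}_{31}$ itself is $2$.
Does $\psi^{\mathrm n}_{ij}$ have non-negative coefficients for all Fano data? Our arguments do not decide this.
\end{question}

\section{Translating to constant terms}\label{sec:ct}

Introduce variables $\vec x=(x_1,\dots,x_d)$, and let $R=\Z[\vec x^{\pm1}][[\vec z]]$ be the ring of power series in $\vec z$ whose coefficients are Laurent polynomials in $\vec x$.
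For $\eta\in\Q[\vec x^{\pm1}][[\vec z]]$ and $\vec u\in\Z^d$, write $[\eta]_{\vec u}\in\Q[[\vec z]]$ for the coefficient of $\vec x^{\vec u}$.
We call $[\eta]_{\vec 0}$ the \emph{constant term}.
Set
\begin{equation}\label{eq:D}
f_i=\sum_{j}z_{ij}\vec x^{\vec v_{ij}},\qquad
f_{ij}=f_i-z_{ij}\vec x^{\vec v_{ij}},\qquad
D=\prod_{i=1}^p(1-f_i).
\end{equation}

\begin{lem}\label{lem:ct}
We have $\phi_0=[1/D]_{\vec 0}$ and $\phi_{ij}=[-\log(1-f_{ij})/D]_{\vec 0}$.
\end{lem}

\begin{proof}
The multinomial theorem gives $1/D=\sum_{\vec k\in\NN^I}A(\vec k)\vec z^{\vec k}\vec x^{\V(\vec k)}$, and hence the first formula.
For the second, differentiate $(1-b)^{-k-1}=\sum_m\binom{k+m}{m}b^m$ with respect to $k$, multiply by $a^k$, and sum over $k\in\NN$:
\[
\frac{-\log(1-b)}{1-a-b}=\sum_{k,m\ge0}\binom{k+m}{m}\bigl(H(k+m)-H(k)\bigr)a^kb^m.
\]
Substituting $a=z_{ij}\vec x^{\vec v_{ij}}$ and $b=f_{ij}$, and dividing by the other factors of $D$, we obtain
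\[
\frac{-\log(1-f_{ij})}{D}=\sum_{\vec k\in\NN^I}A(\vec k)\bigl(H(|\vec k_i|)-H(k_{ij})\bigr)\vec z^{\vec k}\vec x^{\V(\vec k)}.
\]
Its constant term is $\phi_{ij}$.
\end{proof}

\section{Proof of Theorem \ref{thm:naive}}\label{sec:int}

\subsection{Reduction to a congruence}

We say that $\eta\in R$ is \emph{supported in} $S\subset\R^d$ if $[\eta]_{\vec u}=0$ for all $\vec u\notin S$, and \emph{supported in $S$ modulo $n$} if $[\eta]_{\vec u}\in n\Z[[\vec z]]$ for all $\vec u\notin S$.

In this section $\vec z$ may be any finite list of variables, $\Delta$ any convex polytope with $\Delta^\circ\cap\Z^d=\{\vec 0\}$, and $D$ any element of $R$ such that
\begin{equation}\label{eq:hyp}
D|_{\vec z=\vec 0}=1\qquad\text{and}\qquad D\text{ is supported in }\Delta.
\end{equation}
Then $D$ is a unit of $R$ and $[1/D]_{\vec 0}$ is a unit of $\Z[[\vec z]]$, so we may define
\begin{equation}\label{eq:omega}
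\omega=\frac{1/D}{[1/D]_{\vec 0}}\in R,\qquad h_{\vec u}=[\omega]_{\vec u}\in\Z[[\vec z]].
\end{equation}

\begin{thm}\label{thm:general}
If $g\in R$ and $g|_{\vec z=\vec 0}=1$, then $\exp\left([\omega\log g]_{\vec 0}\right)\in\Z[[\vec z]]$.
\end{thm}

Theorem \ref{thm:naive} is a special case.
Indeed, the $D$ of \eqref{eq:D} satisfies \eqref{eq:hyp} because $1-f_i$ is supported in $\Delta_i$, and Lemma \ref{lem:ct} says that $\phi_{ij}/\phi_0=[\omega\log g]_{\vec 0}$ for $g=1/(1-f_{ij})$.

Given a prime $\ell$, let $\eta^\sigma$ be the result of replacing each $\vec z$-variable in $\eta$ by its $\ell$th power, leaving $\vec x$ unchanged.
Let $\Z_{(\ell)}$ be the ring of rationals with denominator prime to $\ell$.
We recall the Dieudonn\'e--Dwork lemma, together with its proof.

\begin{lem}\label{lem:DD}
Let $L\in\Q[[\vec z]]$ vanish at $\vec z=\vec 0$.
If $L-L^\sigma/\ell\in\Z_{(\ell)}[[\vec z]]$ for every prime $\ell$, then $\exp L\in\Z[[\vec z]]$.
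\end{lem}

\begin{proof}
Working degree by degree, write $L=-\sum_{\vec k\ne\vec 0}c_{\vec k}\log(1-\vec z^{\vec k})$ with $c_{\vec k}\in\Q$.
Then $L-L^\sigma/\ell=\sum_{\vec k}c_{\vec k}\sum_{\ell\nmid n}\vec z^{n\vec k}/n$, so $c_{\vec k}\in\Z_{(\ell)}$ by induction on the degree of $\vec z^{\vec k}$.
As $\ell$ is arbitrary, the $c_{\vec k}$ are integers, and $\exp L=\prod_{\vec k}(1-\vec z^{\vec k})^{-c_{\vec k}}\in\Z[[\vec z]]$.
\end{proof}

The congruence we need is the following; it is proved in Section \ref{sec:gauss}.

\begin{prop}\label{prop:gauss}
For every prime $\ell$, every $s\ge0$, and every $\vec u\in\ell^s\Z^d$, we have
\[
h_{\ell\vec u}\equiv h_{\vec u}^\sigma\pmod{\ell^{s+1}}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Working degree by degree in $\vec z$, we can write $g$ as a product of integer powers of the series $(1-\vec z^{\vec k}\vec x^{-\vec u})^{-1}$ with $\vec k\ne\vec 0$, using finitely many factors in each degree.
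The map $g\mapsto\exp([\omega\log g]_{\vec 0})$ is multiplicative and $\vec z$-adically continuous, so we may assume that $g=(1-\vec z^{\vec k}\vec x^{-\vec u})^{-1}$.
Then $L\coloneqq[\omega\log g]_{\vec 0}=\sum_{n\ge1}h_{n\vec u}\vec z^{n\vec k}/n$, and
\[
L-\frac{L^\sigma}{\ell}=\sum_{\ell\nmid n}\frac{h_{n\vec u}}{n}\,\vec z^{n\vec k}
+\sum_{n\ge1}\frac{h_{\ell n\vec u}-h_{n\vec u}^\sigma}{\ell n}\,\vec z^{\ell n\vec k}.
\]
Every term lies in $\Z_{(\ell)}[[\vec z]]$, by Proposition \ref{prop:gauss} applied to $n\vec u$.
We conclude by Lemma \ref{lem:DD}.
\end{proof}

\subsection{Proof of the congruence}\label{sec:gauss}

Fix a prime $\ell$.
The \emph{Cartier operator} $\Car\colon R\to R$ is defined by $[\Car\eta]_{\vec u}=[\eta]_{\ell\vec u}$.
It satisfies $\xi\cdot\Car\eta=\Car\bigl(\xi(\vec x^\ell)\,\eta\bigr)$ for all $\xi,\eta\in R$.
The support of a product lies in the sum of the supports, and convexity gives
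\begin{equation}\label{eq:convex}
a\Delta+b\Delta=(a+b)\Delta,\qquad a\Delta+b\Delta^\circ\subseteq(a+b)\Delta^\circ\qquad(a\ge0,\ b>0).
\end{equation}

\begin{defn}
An element $\eta\in R$ is \emph{$D$-tame} if, for every $r\ge1$, the product $D^r\eta$ is supported in $r\Delta^\circ$ modulo $\ell^r$.
\end{defn}

The $D$-tame elements form a $\Z[[\vec z]]$-module.
It contains $1/D$, because $D^{r-1}$ is supported in $(r-1)\Delta+\{\vec 0\}\subseteq r\Delta^\circ$.
Note also that $D^\sigma$ again satisfies \eqref{eq:hyp}.

\begin{lem}\label{lem:cartier}
If $\eta\in R$ and $\ell\eta$ is $D$-tame, then $\Car\eta$ is $D^\sigma$-tame.
\end{lem}

\begin{proof}
The elements $D^\sigma(\vec x^\ell)$ and $D^\ell$ are congruent modulo $\ell$, and both are supported in $\ell\Delta$.
So $D^\sigma(\vec x^\ell)=D^\ell+\ell G$ with $G\in R$ supported in $\ell\Delta$, and
\[
(D^\sigma)^r\,\Car\eta=\Car\left(\sum_{m=0}^r\binom rm(\ell G)^{r-m}D^{\ell m}\eta\right).
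\]
The summand with $m=0$ is divisible by $\ell^r$.
For $m\ge1$, the hypothesis says that $D^{\ell m}\eta$ is supported in $\ell m\Delta^\circ$ modulo $\ell^{\ell m-1}$, hence modulo $\ell^m$, since $\ell m-1\ge m$.
By \eqref{eq:convex}, the $m$th summand is therefore supported in $\ell r\Delta^\circ$ modulo $\ell^r$.
Applying $\Car$ gives an element supported in $r\Delta^\circ$ modulo $\ell^r$.
\end{proof}

\begin{lem}\label{lem:divisible}
If $\eta$ is $D$-tame and $[\eta]_{\vec 0}=0$, then $\ell^{s+1}$ divides $[\eta]_{\vec u}$ for all $s\ge0$ and $\vec u\in\ell^s\Z^d$.
\end{lem}

\begin{proof}
We use induction on $s$, for all $D$ satisfying \eqref{eq:hyp} at once.
Since $\vec 0$ is the only lattice point of $\Delta^\circ$, tameness with $r=1$ gives $\eta\equiv\lambda/D\pmod\ell$ for some $\lambda\in\Z[[\vec z]]$.
Taking constant terms, we find $\lambda\cdot[1/D]_{\vec 0}\equiv0$, and so $\lambda\equiv0\pmod\ell$.
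Thus $\eta=\ell\eta'$ with $\eta'\in R$, which is the case $s=0$.

By Lemma \ref{lem:cartier}, $\Car\eta'$ is $D^\sigma$-tame, and its constant term vanishes.
For $s\ge1$, the inductive hypothesis now shows that $[\eta]_{\vec u}=\ell\,[\Car\eta']_{\vec u/\ell}$ is divisible by $\ell\cdot\ell^s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
The element $\ell\omega$ is a $\Z[[\vec z]]$-multiple of $1/D$, so it is $D$-tame, and $\Car\omega$ is $D^\sigma$-tame by Lemma \ref{lem:cartier}.
The element $\omega^\sigma$ is a $\Z[[\vec z]]$-multiple of $1/D^\sigma$, so it is $D^\sigma$-tame too.
Both $\Car\omega$ and $\omega^\sigma$ have constant term $1$.
Apply Lemma \ref{lem:divisible} to their difference, whose coefficient of $\vec x^{\vec u}$ is $h_{\ell\vec u}-h_{\vec u}^\sigma$.
\end{proof}

This completes the proof of Theorem \ref{thm:naive}.

\section{Proof of Theorem \ref{thm:pos}}\label{sec:pos}

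We return to the $D$ of \eqref{eq:D}, and define $h_{\vec u}$ by \eqref{eq:omega}; this does not require the data to be Fano.
By Lemma \ref{lem:ct},
\[
\frac{\phi_{ij}}{\phi_0}=\sum_{n\ge1}\frac1n\sum_{\vec u\in\Z^d}[f_{ij}^n]_{-\vec u}\cdot h_{\vec u},
\]
so it is enough to show that each $h_{\vec u}$ has non-negative coefficients.

\begin{lem}\label{lem:sep}
Assume one of the hypotheses of Theorem \ref{thm:pos}.
Let $\vec a,\vec b\in\NN^I$ satisfy $\V(\vec a)=\V(\vec b)$, and suppose that for each $i$ at least one of the blocks $\vec a_i$, $\vec b_i$ is zero.
Then $\V(\vec a)=\vec 0$.
\end{lem}

\begin{proof}
If $p=1$, then $\vec a$ or $\vec b$ is zero.

Suppose that $K$ has rank $1$.
As $-\epsilon\sum\vec v_{ij}\in\Delta$ for small $\epsilon>0$, the line $K\otimes\R$ contains a vector with positive entries.
Hence $\vec a-\vec b\in K$ cannot have entries of both signs, and again $\vec a$ or $\vec b$ is zero.

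Suppose that $\Delta$ is reflexive, so that its facet inequalities have the form $\langle\vec n,\cdot\rangle\le1$ with $\vec n\in\Z^d$.
For each such $\vec n$, the maxima of $\langle\vec n,\cdot\rangle$ on $\Delta_1,\dots,\Delta_p$ are non-negative integers with sum $1$, so they vanish for all but one index $i$.
One of $\vec a_i$, $\vec b_i$ is zero for that index, whence $\langle\vec n,\V(\vec a)\rangle=\langle\vec n,\V(\vec b)\rangle\le0$.
Thus every positive multiple of $\V(\vec a)$ lies in the bounded set $\Delta$, and $\V(\vec a)=\vec 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
By a \emph{walk} we mean a tuple $w=(w_1,\dots,w_p)$, where $w_i$ is a finite, possibly empty, word in the letters $(i,1),\dots,(i,q_i)$.
Concatenation and prefixes are defined componentwise.
Let $\vec k(w)\in\NN^I$ record how often each letter occurs, and say that $w$ \emph{ends at} $\V(\vec k(w))$.
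Then $[1/D]_{\vec u}$ is the sum of $\vec z^{\vec k(w)}$ over the walks ending at $\vec u$.
Call a walk \emph{minimal} if no proper prefix ends at the same point.

Every walk $w$ ending at $\vec u$ has a minimal prefix ending at $\vec u$: take one of least total length.
We claim that it has only one.
Given two such prefixes $w'$ and $w''$, form a third prefix $\bar w$ by taking the shorter word in each component.
Lemma \ref{lem:sep} applies to $\vec a=\vec k(w')-\vec k(\bar w)$ and $\vec b=\vec k(w'')-\vec k(\bar w)$, and shows that $\bar w$ ends at $\vec u$.
By minimality, $w'=\bar w=w''$.

Hence concatenation is a bijection from pairs (minimal walk ending at $\vec u$, walk ending at $\vec 0$) to walks ending at $\vec u$.
It follows that $h_{\vec u}=[1/D]_{\vec u}/[1/D]_{\vec 0}$ is the sum of $\vec z^{\vec k(w)}$ over the minimal walks ending at $\vec u$, so its coefficients are non-negative.
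\end{proof}

\section{Proof of Theorem \ref{thm:true}}\label{sec:true}

Fix $(i,j)$.
Introduce variables $\vec y$ by setting $y_{it}=z_{it}/z_{ij}$ for $t\ne j$, and leaving $z_{ij}$ and the variables of the other blocks as they are.
The monomial $\vec z^{\vec k}$ then has the same exponents in $\vec y$, except that $k_{ij}$ is replaced by $|\vec k_i|$.
For $\vec k\in K$, these exponents are all non-negative exactly when $\vec k\in K_0\sqcup K_{ij}$.
In particular $\phi_0$, $\phi_{ij}$, $\tau_{ij}$ and $\psi^{\mathrm t}_{ij}$ lie in $\Q[[\vec y]]$.

Put $a=z_{ij}\vec x^{\vec v_{ij}}$, $b=f_{ij}$, and $g=1+b/a$.
Both $g$ and the $D$ of \eqref{eq:D} lie in $\Z[\vec x^{\pm1}][\vec y]$ and equal $1$ at $\vec y=\vec 0$, and $D$ is still supported in $\Delta$.
Theorem \ref{thm:true} therefore follows from Theorem \ref{thm:general} in the variables $\vec y$, together with:

\begin{lem}
We have $\phi_{ij}+\tau_{ij}=[(\log g)/D]_{\vec 0}$.
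\end{lem}

\begin{proof}
Differentiate $(1+b/a)^n=\sum_m\binom nm(b/a)^m$ with respect to $n$, multiply by $a^n$, and sum over $n\in\NN$:
\[
\frac{\log g}{1-a-b}=\sum_{n,m\ge0}\frac{\partial}{\partial n}\binom nm\cdot a^{n-m}b^m.
\]
Writing $k=n-m$, the product rule applied to $n(n-1)\cdots(n-m+1)/m!$ gives
\[
\frac{\partial}{\partial n}\binom nm=\frac{n!}{m!}\cdot
\begin{cases}
\bigl(H(n)-H(k)\bigr)/k!&\text{if }k\ge0,\\
(-1)^{k+1}(-k-1)!&\text{if }k<0.
\end{cases}
\]
Now expand $b^m$, divide by the other factors of $D$, and take the constant term, as in Lemma \ref{lem:ct}.
Here $k=k_{ij}$ and $n=|\vec k_i|$, so the terms with $k\ge0$ add up to $\phi_{ij}$, and those with $k<0$ add up to $\tau_{ij}$.
\end{proof}

\end{document}
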